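# Random Cayley and Haar graphs of logarithmic valency are regular representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any group of order $n$. We prove that a random Cayley digraph of $G$ of expected valency $k$, where $C\log n\le k\le n/2$, has automorphism group exactly $G$ with probability at least $1-e^{-ck}$. The same holds for Haar digraphs, for Haar graphs of nonabelian groups, and for undirected Cayley graphs outside the two classical exceptional families. The valency threshold and the error term are optimal up to the absolute constants $C$ and $c$. The previous general results, including the solutions of the Babai–Godsil and Babai–Godsil–Imrich–Lovász conjectures, concern valency about $n/2$.

## 1. Introduction

Let $G$ be a group of order $n$ and let $S,S'\subseteq G$. Logarithms are to base 2.

- The *Cayley digraph* $\mathrm{Cay}(G,S)$ has vertex set $G$ and arcs $g\to sg$ for $s\in S$. It is a graph if $S=S^{-1}$. We allow $1\in S$, since loops do not affect the automorphism group.
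- The *Haar graph* $B(S)$ has sides $X=\{g_0:g\in G\}$ and $Y=\{g_1:g\in G\}$, and edges $\{g_0,(sg)_1\}$ for $s\in S$.
- The *Haar digraph* $\mathrm{Haar}(G,S,S')$ has arcs $g_0\to(sg)_1$ for $s\in S$ and $g_1\to(s'g)_0$ for $s'\in S'$.

The group $G$ acts on each of these by right multiplication. If there are no other automorphisms, we speak of a DRR (Cayley digraph), GRR (Cayley graph), HGR (Haar graph) or HDR (Haar digraph).

### Previous results

The finite groups admitting such representations were classified by Babai [2] for DRRs, by Hetzel and Godsil [11] for GRRs, by Du, Feng and Spiga [9] for HDRs, and by Morris and Spiga [17] for HGRs. The last result solved a problem posed in [9]. Apart from finitely many groups, the only exceptions are abelian groups for HGRs, and abelian groups of exponent greater than 2 and generalised dicyclic groups for GRRs.

Behind these classifications lies the expectation that unforced symmetry is rare. For a *uniformly* random connection set this is known.

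- Morris and Spiga [16] proved the Babai–Godsil conjecture [5] that almost all Cayley digraphs are DRRs. Their failure probability is $2^{-\Omega(n^{0.499}/\log^3n)}$.
- Xia and Zheng [23] proved the Babai–Godsil–Imrich–Lovász conjecture, the analogue for GRRs, with a bound of the same form.
- Gan, Spiga and Xia [10] proved the analogue for HGRs.

In a related direction, Su and Xia [21] recently proved that all but an exponentially small proportion of vertex-transitive graphs and digraphs are Cayley.

These are statements about dense graphs. Even the best possible bound for uniformly random sets (see Section 8) says nothing about sets of size below $n/5$. To my knowledge, sparse analogues were known only for particular families of groups.

### New results

**Theorem 1.** *There are absolute constants $C,c>0$ with the following property. Let $G$ be a group of order $n\ge2$, and let*
$$\frac{C\log n}{n}\le p\le\frac12 .$$
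*Let $S,S'$ be independent random subsets of $G$, containing each element independently with probability $p$. Let $S^{\pm}$ be a random inverse-closed subset, containing each set $\{g,g^{-1}\}$ independently with probability $p$. Each of the following holds with probability at least $1-e^{-cpn}$.*

(a) *$\mathrm{Cay}(G,S)$ is a DRR.*

(b) *$\mathrm{Cay}(G,S^\pm)$ is a GRR, provided $G$ is neither abelian of exponent greater than 2 nor generalised dicyclic.*

(c) *$B(S)$ is an HGR if $G$ is nonabelian, and $|\mathrm{Aut}\,B(S):G|=2$ if $G$ is abelian.*

(d) *$\mathrm{Haar}(G,S,S')$ is an HDR.*

Both bounds are optimal up to constants. If $G=C_2^d$ or $\mathrm{Sym}(3)\times C_2^d$ and $pn\le\frac12\log n$, the graphs are disconnected with probability tending to 1. For every $G$, the connection set is empty with probability at least $e^{-2pn}$.

If $k=pn$ is an integer, then $\Pr(|S|=k)=\Omega(k^{-1/2})$. Conditioning, and adjusting the constants, gives a version with prescribed valency. In particular, it covers the regular Haar digraphs considered in [9].

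**Corollary 2.** *Let $C\log n\le k\le n/2$. All but a proportion $e^{-ck}$ of the $k$-subsets of $G$ give a DRR, and also an HGR if $G$ is nonabelian. All but a proportion $e^{-ck}$ of the pairs of $k$-subsets give an HDR.*

### Method

As in [5, 16], we study a group $A$ of automorphisms in which $G$ is maximal. Expansion shows that $|A|$ is quasipolynomial in $n$. A union bound then settles all valencies above $\log^{13}n$.

To reach logarithmic valency we use an encoding argument (Lemma 10). If an extra automorphism normalises a large subgroup of $G$, then a fixed proportion of the generators can be reconstructed cheaply from the others. Excluding this forces $A$, modulo the core of $G$, to be only polynomially larger than $G$ modulo that core. Automorphisms of undirected graphs that merely invert generators need a separate argument.

The proof uses the classification of finite simple groups through the results quoted below.

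## 2. Notation and quoted results

Put $k=pn$ and $\varepsilon=10^{-3}$. Implied constants are absolute, and $c$ denotes a positive absolute constant that may change. The constant $C$ is chosen last. Since $C\log n\le k\le n/2$, we may assume that $n$ and $k/\log n$ are as large as we wish.

An event holds *with exponential probability* (w.e.p.) if it fails with probability at most $e^{-ck}$. The *sparse range* is $k\le\log^{13}n$, and the *dense range* is $k>\log^{13}n$.

We treat two models together. In each, $G$ is partitioned into *colours* $[g]$, and $S$ contains each colour independently with probability $p$.

- **Model D.** Here $[g]=\{g\}$, and $\mathcal A(S)$ is the group of automorphisms of $B(S)$ that preserve each side.
- **Model U.** Here $[g]=\{g,g^{-1}\}$, the group $G$ is as in Theorem 1(b), and $\mathcal A(S)=\mathrm{Aut}\,\mathrm{Cay}(G,S)$. This group acts on $B(S)$ by acting in the same way on both sides.

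The edge $\{g_0,(sg)_1\}$ has *label* $s$ and *colour* $[s]$. The action of $G$ preserves labels. Most of the paper proves the following statement.

**Theorem 3.** *In both models, w.e.p. $\mathcal A(S)=G$.*

We use the following known facts.

**(F1)** Every generating set of a group of order $x$ contains one of size at most $\log x$. So the group has at most $2^{\log^2x}$ subgroups and at most $2^{\log^2x}$ automorphisms. It has $O(x^{3/2})$ maximal subgroups [15]. Following maximal chains, we see that $G$ has at most $m^{O(\log n)}$ subgroups of index $m$.

**(F2)** There are $2^{O(\log^3x)}$ groups of order at most $x$ [19]. Hence there are $2^{O(\log^3x)}$ groups $A$ with $G\le A\le \mathrm{Sym}(G)$ and $|A|\le x$: choose the abstract group, the embedding of $G$, and the stabiliser of $1$.

**(F3)** A group with an automorphism inverting more than $3/4$ of its elements is abelian (a classical result of Miller).

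**(F4)** There are at most two simple groups of each order. Let $T$ be nonabelian simple, and let $\mu(T)$ be the least index of a proper subgroup. Then $T$ is 2-generated, so $|\mathrm{Aut}\,T|\le|T|^2$. If $T$ is sporadic or of Lie type, then $\log|T|=O(\log^2\mu(T))$. If $T$ is of Lie type and bounded rank, then $|T|\le\mu(T)^{O(1)}$. See [14, Chapter 5] for the orders and degrees. If $T$ is a section of $\mathrm{Sym}(d)$, then $\mu(T)\le d$.

**(F5)** (Collins [7].) Let $K$ be a finite linear group of degree $d\ge 2$ in characteristic $r>0$, with $O_r(K)=1$. Then $K$ has an abelian normal subgroup $D$ with $|K:DE|\le d^{O(d)}$, where $E$ is the product of the components of $K$ of Lie type in characteristic $r$.

**(F6)** (Guralnick–Robinson [13].) A finite group $J$ has at most $|J|\,|J:F(J)|^{-1/2}$ conjugacy classes, where $F(J)$ is the Fitting subgroup.

**(F7)** A soluble completely reducible subgroup of $\mathrm{GL}(V)$, with $V$ finite, has order at most $|V|^3$ (Pálfy, Wolf [18]). A nilpotent subgroup of $\mathrm{Sym}(d)$ has order at most $2^d$ (Dixon [8]).

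**(F8)** (O'Nan–Scott and Guralnick [12].) Suppose a primitive group of 2-power degree has a nonabelian minimal normal subgroup. Then that subgroup is the socle $T^\ell$, and its point stabiliser is isomorphic to $R^\ell$. Here $(T,R)$ is $(\mathrm{Alt}(2^a),\mathrm{Alt}(2^a-1))$ with $a\ge3$, or $(\mathrm{PSL}_2(q),C_q\rtimes C_{(q-1)/2})$ with $q\ge7$ a Mersenne prime. In both cases $|\mathrm{Out}\,T|=2$.

**(F9)** (Spiga [20]; see [23, Lemma 2.3].) In Model U, let $G<A\le\mathrm{Sym}(G)$, and let $H$ be the stabiliser of $1$. The number of orbits on $G$ of the group generated by $H$ and inversion is at most the number of colours minus $n/96$. Consequently
$$|\{g\in G:g^H\subseteq[g]\}|\le 95n/96 .$$

**(F10)** Suppose $j$ pairwise commuting finite perfect groups each act nontrivially on a vector space over an algebraically closed field, and together act irreducibly. Then the dimension is at least $2^j$, because the module is a tensor product.

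## 3. Typical properties of $S$

By Chernoff's inequality, for fixed $W\subseteq G$ and fixed $\delta>0$, w.e.p.
$$|S\cap W|\le p|W|+\delta k. \tag{1}$$

Call $j$ ordered pairs of elements of $G$ *disjoint* if their $2j$ entries have distinct colours. For a fixed relation $\mathcal R\subseteq G\times G$, a union bound gives
$$\Pr\big(\mathcal R\cap(S\times S)\text{ contains $j$ disjoint pairs}\big)\le (p^2|\mathcal R|)^j/j!. \tag{2}$$

A permutation $\pi$ of $G$ *recolours* $g$ if $g^\pi\notin[g]$. If $\pi$ recolours every element of $Z$, a greedy choice gives at least $|Z|/8$ disjoint pairs $(z,z^\pi)$ with $z\in Z$.

**Lemma 4.** *Fix a family $\mathcal F$ of permutations of $G$. Suppose $\log|\mathcal F|\le2\log^2n$ in the sparse range, and $\log|\mathcal F|=O(\log^{12}n)$ in the dense range. Then w.e.p. no $\pi\in\mathcal F$ both preserves $S$ and recolours more than $\varepsilon k/3$ elements of $S$.*

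*Proof.* Fix $\pi$. In the sparse range, apply (2) to the graph of $\pi$ with $j=\lceil\varepsilon k/24\rceil$. The probability is at most $(k^2/n)^j\le n^{-j/2}$.

In the dense range, let $Z$ be the set of elements recoloured by $\pi$. If $|Z|\le\varepsilon n/6$, use (1). Otherwise there are at least $\varepsilon n/48$ disjoint pairs $(z,z^\pi)$. Each must lie wholly inside or wholly outside $S$, and this has probability at most $(1-p)^{\varepsilon n/48}$.

Now sum over $\mathcal F$. ∎

The next lemma is a form of the sample compression argument of Littlestone and Warmuth.

**Lemma 5.** *Fix a constant $b$. For each $I\subseteq G$ with $|I|\le2\log n$, fix a family $\mathcal W(I)$ of at most $n^b$ subsets of $G$. Then w.e.p. $|S\cap W|\le p|W|+\varepsilon k$ for all such $I\subseteq S$ and all $W\in\mathcal W(I)$.*

*Proof.* Put $t=\lfloor 2\log n\rfloor$. Conditioning on $I\subseteq S$ adds at most $2t\le\varepsilon k/2$ elements to $S$. By (1), the conditional failure probability for each $W$ is at most $e^{-ck}$. Counting sets $I$ by the number of colours they meet gives
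$$\sum_I\Pr(I\subseteq S)\le\sum_{i\le t}\frac{(3k)^i}{i!}\le\Big(\frac{3ek}{t}\Big)^t .$$
Finally, $n^b(3ek/t)^t\le e^{ck/2}$ when $C$ is large. ∎

Put $m_0=k^2$ in the sparse range and $m_0=10^5k$ in the dense range. For $Q\le G$, put $\mathrm{Sq}(Q)=\{g:g^2\in Q\}$.

**Lemma 6.** *There is a constant $\gamma>0$ such that w.e.p. the following hold for both $S$ and $S^{-1}$.*

**(R1)** *The biadjacency matrix of $B(S)$ is within $\varepsilon k$, in operator norm, of the matrix with all entries $p$.*

**(R2)** *$|S\setminus Sg|\ge k/100$ for all $g\ne1$.*

**(R3)** *$|S\cap\mathrm{Sq}(Q)|\le p|\mathrm{Sq}(Q)|+\varepsilon k$ for all $Q\le G$.*

**(R4)** *If $|G:Q|\ge m_0$, then $S\cap Qs\subseteq[s]$ for all but at most $\varepsilon k$ elements $s\in S$.*

**(R5)** *In the dense range, if $|G:Q|=f<m_0$, then every union of at most $\gamma f$ right cosets of $Q$ contains fewer than $k/100$ elements of $S$.*

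*Proof.* The sets $S$ and $S^{-1}$ have the same distribution, so we consider only $S$.

(R1) is a version of the Alon–Roichman theorem [1]. The difference of the two matrices is a sum of independent centred matrices, one for each colour. Each has norm at most 2, and the variance parameter is at most $4k$. The matrix Bernstein inequality [22] bounds the failure probability by $2ne^{-ck}$.

(R2) An element $g\ne1$ has at most $3n/4$ square roots. Indeed, $u^2=(uv)^2$ implies $u^{-1}vu=v^{-1}$. If there were more roots, (F3) would make $G$ abelian, and then of exponent 2, which is impossible.

Thus $u\mapsto ug^{-1}$ recolours at least $n/4$ elements, giving at least $n/32$ disjoint pairs. For these pairs, the events "$u\in S$ and $ug^{-1}\notin S$" are independent, each of probability at least $p/2$. Apply Chernoff's inequality and sum over $g$.

(R3) Apply Lemma 5 with $\mathcal W(I)=\{\mathrm{Sq}(\langle s^2:s\in I\rangle)\}$. Given $Q$, choose $I\subseteq S\cap\mathrm{Sq}(Q)$ of size at most $\log n$ whose squares generate $\langle s^2:s\in S\cap\mathrm{Sq}(Q)\rangle$. The corresponding $W$ satisfies $S\cap\mathrm{Sq}(Q)\subseteq W\subseteq\mathrm{Sq}(Q)$.

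(R4) Let $f=|G:Q|$. Take a maximal family of disjoint pairs from $S$, each pair lying in one right coset of $Q$. If there are $i$ pairs, their colours cover at most $4i$ elements. The uncovered elements of $S$ in any one coset have the same colour. So an uncovered exceptional element shares its coset with a covered element, and there are at most $12i$ exceptional elements in all.

By (2) with $j=\lceil\varepsilon k/12\rceil$, the failure probability for $Q$ is at most $(12ek/(\varepsilon f))^j$. In the dense range this is at most $2^{-j}$, and there are at most $2^{\log^2n}$ subgroups. In the sparse range it is at most $f^{-j/3}$, and there are $f^{O(\log n)}$ subgroups of index $f$. Both union bounds succeed.

(R5) If $\gamma\le\varepsilon$, then by (1) a given union fails with probability at most $e^{-ck}$, with $c$ independent of $\gamma$. There are at most $2^{\log^2n}(e/\gamma)^{\gamma m_0}$ unions. Take $\gamma$ small. ∎

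From now on we assume (R1)–(R5). Let $K\le G$. There are $|K|\,|S\cap gK|$ edges between the copy of $K$ in $X$ and the copy of $gK$ in $Y$. So (R1) gives
$$\big|\,|S\cap gK|-p|K|\,\big|\le\varepsilon k. \tag{3}$$
In particular, $\big||S|-k\big|\le\varepsilon k$, and a coset of a proper subgroup contains at most $(\frac12+\varepsilon)k$ elements of $S$. Also $B(S)$ is connected, with second eigenvalue at most $\varepsilon k$.

The next argument is Babai's spectral bound on the number of moved points [4].

**Lemma 7.** *Every nonidentity element of $\mathcal A(S)$ moves at least $n/200$ vertices on each side.*

*Proof.* Suppose $a$ moves $z_0$ vertices of $X$ and $z_1$ vertices of $Y$. If $v^a\ne v$, then $a$ moves every neighbour of $v$ that is not adjacent to $v^a$. By (R2) there are at least $k/100$ of these. Counting edges between moved vertices with (R1),
$$\tfrac{k}{100}\max(z_0,z_1)\le pz_0z_1+\varepsilon k\sqrt{z_0z_1}.$$
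Hence $\min(z_0,z_1)\ge(\frac1{100}-\varepsilon)n$. ∎

## 4. A minimal overgroup

Suppose $\mathcal A(S)\ne G$. Choose $A\le\mathcal A(S)$ in which $G$ is a maximal subgroup. The following notation is fixed until the end of Section 7.

Let $N$ be the core of $G$ in $A$, put $m=|G:N|$, and use bars for images modulo $N$. Let $\bar M=M/N$ be a minimal normal subgroup of $\bar A$. Then $A=MG$, and one of two cases holds.

- $\bar M$ is an elementary abelian $r$-group, $\bar M\cap\bar G=1$, and $\bar G$ acts faithfully and irreducibly on $\bar M$.
- $\bar M=T^\ell$ with $T$ nonabelian simple, and $\bar G$ permutes the factors transitively.

On each side, the $M$-orbits form a $G$-invariant partition. They are therefore the right cosets of a subgroup of $G$ containing $N$.

Let $H$ be the stabiliser of $1_0$ in $A$. We let $H$ act on $G$ through its action on $Y$, so that $H$ preserves $S$. Put
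$$P=\{g\in G:g^H\subseteq[g]\}.$$
Since $A=HG$, the group $A$ preserves the colour of every edge with label in $S\cap P$.

We shall use the following observation.

$(\ast)$ *If $K\trianglelefteq A$ and $K_{1_0}\neq1$, then at most $(\frac12+\varepsilon)k$ elements $s\in S$ satisfy $K_{s_1}=K_{1_0}$.*

Indeed, $\{g:K_{g_1}=K_{1_0}\}$ is empty or a coset of $N_G(K_{1_1})$. It is not all of $G$, by Lemma 7. So (3) applies.

Call $A$ *recolouring* if $|S\setminus P|>\varepsilon k$. In Model D this always holds, by $(\ast)$ with $K=A$. A random element of $H$ recolours a given $s\notin P$ with probability at least $1/3$. Therefore
$$A\text{ recolouring}\ \Longrightarrow\ \text{some }h\in H\text{ recolours more than }\varepsilon k/3\text{ elements of }S. \tag{4}$$

**Lemma 8.** *Let $\bar M$ be abelian. Suppose that $M$ has at least $m_0$ orbits on each side, or that $A$ is not recolouring. Then $M$ is semiregular or $|\bar M|\le2^{90}$. In the latter case $m\le b_0:=2^{8100}$.*

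*Proof.* Put $W=M_{1_0}$ and $S^*=\{s\in S:s^W\subseteq[s]\}$. Under either hypothesis $|S^*|\ge(1-2\varepsilon)k$; in the first case this follows from (R4).

In Model D, we have $W\le M_{s_1}$ for $s\in S^*$. The same argument with the sides exchanged shows that all vertex stabilisers in $M$ have equal order. So $W=M_{s_1}$ for $s\in S^*$, and $(\ast)$ gives $W=1$.

In Model U, identify both sides with $G$ and suppose $W\ne1$. The fixed points of $W$ form the proper subgroup $K=N_G(W)$. Let $Q$ be the $M$-orbit of $1$. By (3), $S^*$ generates $G$, so $S^*\not\subseteq K$.

For $s\in S^*\setminus K$, the orbit $s^W=\{s,s^{-1}\}$ has length two and lies in $Qs$. Hence $s^2\in Q$. As $W$ embeds in $\bar M$, we also get $r=2$. Thus $S^*\subseteq K\cup\mathrm{Sq}(Q)$, and (3) and (R3) give
$$|K|+|\mathrm{Sq}(Q)|\ge(1-4\varepsilon)n. \tag{5}$$

*Suppose $|G:K|\le10$.* Then there are at most ten distinct stabilisers $M_g=W^g$. For $s\in S^*$, the intersection $M_g\cap M_{sg}$ has index at most 2 in both groups. Since $S^*$ generates $G$, we can list the stabilisers so that each meets an earlier one in a subgroup of index at most 2. Their total intersection is trivial, so $|W|\le2^9$. They generate a normal subgroup of $A$ not contained in $N$, so their images generate $\bar M$. Hence $|\bar M|\le2^{90}$.

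*Suppose $|G:K|>10$.* Then (5) gives $|\mathrm{Sq}(Q)|>3n/4$. Let $\theta$ be the permutation character of $G$ on the cosets of $Q$, of degree $f$. It has $f_1=|G:QG^2|$ real linear constituents, where $G^2$ is the subgroup generated by the squares. Every other constituent $\chi$ has Frobenius–Schur indicator at most $\chi(1)/2$. Thus
$$\frac{3f}4<\frac{f\,|\mathrm{Sq}(Q)|}{n}=\frac1n\sum_{g\in G}\theta(g^2)\le f_1+\frac{f-f_1}2 .$$
So $f_1>f/2$. As $f_1$ divides $f$, we get $f=f_1$, which is a power of 2. Also $|Q:N|=|\bar M|/|W|$ is a power of 2. So $\bar G$ is a 2-group acting irreducibly in characteristic 2, and $|\bar M|=2$.

The bound on $m$ holds because $\bar G\le\mathrm{Aut}\,\bar M$. ∎

**Lemma 9.** *If $\bar M=T^\ell$ is nonabelian, then $\ell=O(\log^2n)$ and $\log|A|=O(\log^4n)$.*

*Proof.* If $C_M(N)\le N$, then $|M|\le n|\mathrm{Aut}\,N|$ and both claims follow.

Otherwise $M=C_M(N)N$. Then $C_M(N)$ is a central extension of $T^\ell$, so it has commuting quasisimple components $L_1,\dots,L_\ell$. By Lemma 7, the fixed space of each $L_i$ in $\mathbb C^X$ has codimension at least $n/400$. By averaging, at least $\ell/400$ of the $L_i$ act nontrivially on some irreducible constituent for $L_1\cdots L_\ell$. So (F10) gives $\ell\le400\log n$.

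If $T$ is not alternating, (F4) gives $\log|T|=O(\log^2n)$.

If $T=\mathrm{Alt}(t)$, we argue as in [6]. Some $a\in A$ has order divisible by every odd prime $u\le\sqrt t$. Apply Lemma 7 to a power of $a$ of order $u$. It shows that at least $n/200$ points of $X$ lie in $a$-cycles of length divisible by $u$. Averaging over $X$ gives $\sum_u\log u\le200\log n$. By Chebyshev's estimates, $t=O(\log^2n)$, so $\log|T|=O(\log^3n)$.

Finally, $|A|\le n|T|^\ell$. ∎

## 5. The dense range

We claim that $\log|A|=O(\log^4n)$. By Lemmas 8 and 9, we may assume that $\bar M$ is abelian and that $M$ has fewer than $m_0$ orbits on one side. By symmetry, take that side to be $X$.

First, the pointwise stabiliser of an orbit $x^M$ has index at most $n^{1+\log n}$ in $M$. To see this, write $M=\langle M_x,u_1,\dots,u_j\rangle$ with $j\le\log n$. Suppose $w\in M_x$ fixes every $x^{u_i}$. Then $u_iwu_i^{-1}w^{-1}\in N\cap M_x=1$. Also $M_x$ is abelian, since it embeds in $\bar M$. So $w$ is central in $M$ and fixes $x^M$ pointwise.

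Next, let $y\ne y'$ be vertices of $Y$. By (R2) and (R5), more than a proportion $\gamma$ of the $M$-orbits on $X$ contain a vertex adjacent to $y$ but not to $y'$. Choosing orbits at random, as in [3], we find $O(\log n)$ orbits that separate all pairs $y,y'$ in this way. An element fixing these orbits pointwise fixes $Y$ pointwise, and so is trivial. Hence $\log|M|=O(\log^3n)$, which proves the claim.

By (F2), the group induced by $A$ on $Y$ belongs to a family of $2^{O(\log^{12}n)}$ groups, each of order $2^{O(\log^4n)}$. This family does not depend on $S$.

In Model U, (F9), (1) and a union bound show that w.e.p. $|S\cap P|\le(\frac{95}{96}+\varepsilon)k$ for every group in the family. So $A$ is recolouring in both models. Now (4) contradicts Lemma 4, applied to all elements of all groups in the family. This proves Theorem 3 in the dense range.

## 6. The sparse range: recolouring groups

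In this section and the next, $k\le\log^{13}n$. Put
$$L=2^{\sqrt{\log n}}.$$
Then $L$ exceeds any fixed power of $k$ when $n$ is large.

### 6.1 The encoding argument

An automorphism *disturbs* a colour if it maps some edge of that colour to an edge of another colour.

**Lemma 10.** *W.e.p., no $a\in\mathcal A(S)$ both disturbs more than $\varepsilon k/2$ colours and normalises a subgroup $Q\le G$ of index at most $L$.*

*Proof.* Suppose $S$ satisfies (R1) and admits such $a$ and $Q$. Multiply $a$ by an element of $G$ so that it fixes $1_0$. It still disturbs the same colours. The map $\alpha(q)=a^{-1}qa$ is an injective homomorphism $Q\to G$, and $(q_0)^a=\alpha(q)_0$ for $q\in Q$.

*Step 1: remove some colours.* For each disturbed colour $\kappa$, choose an edge $e_\kappa$ of that colour whose image has colour $\phi(\kappa)\ne\kappa$. The graph of a function without fixed points is 3-colourable. So there is a set $\mathcal C$ of exactly $j=\lceil\varepsilon k/6\rceil$ disturbed colours with $\phi(\mathcal C)\cap\mathcal C=\emptyset$. Let $S^-$ be $S$ with these colours removed.

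Let $B'$ be the spanning subgraph of $B(S)$ consisting of the edges $e$ such that both $e$ and $e^a$ have labels in $S^-$. It is $Q$-invariant, because $(e^q)^a=(e^a)^{\alpha(q)}$. At most $4j\le\varepsilon k$ edges have been deleted at each vertex.

*Step 2: find short walks.* Let $Z$ be a set of at most $n$ vertices. By the spectral gap, at least $(|S|-\varepsilon k)|Z|/2$ edges of $B(S)$ leave $Z$. So at least $|S||Z|/3$ edges of $B'$ leave $Z$, and $Z$ has at least $|Z|/3$ outside neighbours in $B'$.

Hence $B'$ is connected. Also, for some $\rho=O(\log L)$, the $\rho$-neighbourhood in $B'$ of any $Q$-orbit contains more than half the vertices. Any two such neighbourhoods meet. By $Q$-invariance, every vertex is within $B'$-distance $2\rho$ of $Q_0=\{q_0:q\in Q\}$.

It follows that $Q$ is generated by the elements $q$ for which $q_0$ is within $B'$-distance $4\rho+1$ of $1_0$. Indeed, follow a path from $1_0$ to any point of $Q_0$, and replace each vertex by a nearest point of $Q_0$. The quotients of consecutive points are elements of this kind.

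*Step 3: encode $\alpha$.* A walk from $1_0$ is determined by its sequence of labels. Choose at most $\log n$ generators of $Q$ as in Step 2. For each, take a walk in $B'$ of length at most $4\rho+1$ from $1_0$ to the corresponding point of $Q_0$. Record its labels and the labels of its image under $a$. All these labels lie in $S^-$, and they determine $Q$ and $\alpha$.

*Step 4: encode the removed colours.* For $\kappa\in\mathcal C$, join both ends of $e_\kappa$ to $Q_0$ in $B'$. Translate the resulting walk by an element of $Q$ so that it starts at $1_0$. It has length at most $4\rho+1$ and ends at some $q_0\in Q_0$.

Exactly one of its labels lies outside $S^-$, and that label belongs to $\kappa$. All labels of its image lie in $S^-$. Record both label sequences, with a blank in place of the exceptional label.

The image sequence determines $\alpha(q)$, and hence $q$. The first sequence expresses $q$ as a product in which the unknown label occurs exactly once, with exponent $\pm1$. So that label, and hence $\kappa$, is determined.

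*Step 5: count.* Fix an ordering of $G$, and record each label by its position in $S^-$. Then $S$ is determined by $S^-$ and a string of length $O((\log n+j)\rho)$ over a fixed alphabet of size $O(k)$. There are $\exp\big(O(k\sqrt{\log n}\,\log\log n)\big)$ such strings.

The probability of the outcome $S$ is $(p/(1-p))^j\le n^{-j/2}$ times the probability of the outcome $S^-$. Summing over $S^-$ and over strings, the total probability is at most
$$\exp\big(O(k\sqrt{\log n}\,\log\log n)\big)\,n^{-\varepsilon k/12}\le e^{-k}.\qquad∎$$

For the rest of this section, assume that $A$ is recolouring and that the conclusion of Lemma 10 holds. Any $a\in A\setminus G$ generates $A$ together with $G$. It therefore disturbs every colour meeting $S\setminus P$. Hence
$$\text{no element of }A\setminus G\text{ normalises a subgroup of }G\text{ of index at most }L. \tag{6}$$
In particular, $m>L$.

### 6.2 A polynomial bound

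**Lemma 11.** *$|\bar M|\le m^{O(1)}$.*

*Proof.* **Abelian case.** Let the $M$-orbits on one side be the cosets of $Q$. Then $|\bar Q|$ divides $|\bar M|$, so $\bar Q$ is an $r$-group. It therefore centralises a nonidentity element of $\bar M$. A preimage of this element lies outside $G$ and normalises $Q$. By (6), $|G:Q|>L\ge m_0$.

This holds on both sides, and $m>b_0$. By Lemma 8, $M$ is semiregular, so $|\bar M|\le m$.

**Nonabelian case.** No simple factor of $\bar M$ lies in $\bar G$. So each nonidentity conjugacy class of the first factor contains some $\bar a\notin\bar G$. A preimage of $\bar a$ normalises the preimage of $C_{\bar G}(\bar a)$. By (6), $\bar a$ has more than $L$ conjugates under $\bar G$. Thus $\ell|T|>L$. If $T=\mathrm{Alt}(t)$, using 3-cycles gives $\ell t^3>L$. By Lemma 9,
$$|T|\ge L^{1/2},\qquad\text{and}\qquad t\ge L^{1/4}\ \text{ if }T=\mathrm{Alt}(t).$$

Since $B(S)$ is connected, we can fix neighbourhoods of vertices one after another, starting at $1_0$. This gives a subnormal series of $H$ whose factors embed in $\mathrm{Sym}(|S|)$. So all primes dividing $|H|$ are at most $|S|$. By (F4),
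$$\text{every simple section of $H$ of Lie type has order }2^{O(\log^2k)}. \tag{7}$$

If $T=\mathrm{Alt}(t)$, the primes in $(t/2,t]$ divide $|A|=n|H|$ but not $|H|$. Their product is at least $2^{ct}>n$, a contradiction. As $|T|$ is large, $T$ is of Lie type.

Let $K_i$ be the projection of $M_{1_0}N/N$ to the $i$th factor of $\bar M$. Each $K_i$ is a section of $H$, and
$$\prod_i|T:K_i|\le|M:M_{1_0}N|\le m .$$
It therefore suffices to show that $|T:K_i|\ge|T|^c$. By (7), $K_i\ne T$. So (F4) settles groups of bounded rank.

It remains to treat classical groups $T\le\mathrm{PGL}_d(q)$, where $\mathbb F_q^d$ is the natural module and $d$ exceeds a large absolute constant. Let $r$ be the characteristic. The order formulae give
$$c\,d^2\log q\le\log|T|_{r'}\le\log|T|\le d^2\log q .$$
In particular $d\log q\ge\frac12(\log n)^{1/4}$.

Let $\hat K$ be the preimage of $K_i$ in $\mathrm{GL}_d(q)$, and put $K=\hat K/O_r(\hat K)$. Then $K$ acts faithfully and completely reducibly on the direct sum of the composition factors of $\mathbb F_q^d$. Take $D$ and $E$ as in (F5).

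The group $DZ(E)$ is an abelian $r'$-subgroup of $\mathrm{GL}_d(q)$, so it has order at most $q^d$. By (F10), applied to the irreducible constituents of $E$, there are at most $d$ components in $E$. With (7), this gives
$$\log|K_i|_{r'}\le\log|K|=O(d\log d+d\log q+d\log^2k).$$
Since $d$ is large and $\log^2k=o(d\log q)$, this is at most $\frac12\log|T|_{r'}$. Hence $|T:K_i|\ge|T|_{r'}^{1/2}\ge|T|^c$. ∎

### 6.3 Counting quotient actions

The group $A$ acts on the $N$-orbits in $Y$, which we identify with $G/N$. Call $N$, together with the induced permutation group on $G/N$, the *quotient datum* of $A$. The next lemma does not assume that $A$ is recolouring.

**Lemma 12.** *Fix a constant $b$. As $S$ and $A$ vary, there are at most $m^{O(\log n)}$ quotient data with $|G:N|=m\ge2$ and $|\bar M|\le m^b$.*

*Proof.* By (F1) there are $m^{O(\log n)}$ choices for $N$. The induced group is an image of $\bar M\rtimes\bar G$, so we count these semidirect products.

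If $\bar M$ is abelian, there are at most $m^b$ primes, and at most $m$ irreducible $\bar G$-modules over each prime field.

If $\bar M=T^\ell$, there are $m^{O(1)}$ choices for $(T,\ell)$. Up to relabelling, there are at most $2^{\log^2m}$ transitive actions of $\bar G$ on the factors. Given this action, each of at most $\log m$ generators of $\bar G$ can act in at most $|\mathrm{Aut}\,T|^\ell\le m^{2b}$ ways.

Finally, the action on $G/N$ extends the regular action of $\bar G$, so it is determined by the stabiliser of the identity. This is a subgroup of a group of order at most $m^{b+1}$, giving $2^{O(\log^2m)}$ choices. ∎

Take $h$ as in (4), and put
$$\mathcal R=\{(g,g'):(Ng)^h=Ng'\}.$$
Then $|\mathcal R|=n^2/m$, and $\mathcal R\cap(S\times S)$ contains $j=\lceil\varepsilon k/24\rceil$ disjoint pairs. By Lemmas 11 and 12, for each $m$ the relation $\mathcal R$ lies in a fixed family of size $m^{O(\log n)}$. By (2), the total probability is at most
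$$\sum_{m>L}m^{O(\log n)}(k^2/m)^j\le\sum_{m>L}m^{-j/4}\le e^{-ck}.$$
So w.e.p. there is no recolouring $A$. This completes the proof of Theorem 3 in Model D.

## 7. The sparse range: groups that preserve most colours

Suppose now that $A$ is not recolouring. Then we are in Model U, and we identify both sides with $G$. We have
$$|S\cap P|\ge(1-2\varepsilon)k. \tag{8}$$
By (3), $S\cap P$ generates $G$. Let $b_1\ge b_0$ be a sufficiently large absolute constant.

### 7.1 The case $m\le b_1$

Choose a generating set $I\subseteq S\cap P$ of size at most $\log n$, and choose $1\ne h\in H$. For $s\in I$ and $x\in G$, we have
$$(sx)^h=s^{\eta(s,x)}x^h$$
for some $\eta(s,x)\in\{\pm1\}$. Since $h$ normalises $N$, the sign can be chosen to depend only on $s$ and $xN$.

So $h$ is determined by $I$, $N$ and at most $b_1\log n$ signs. Hence so are $A=\langle G,h\rangle$ and $P$. For each $I$ this leaves $n^{O(1)}$ possible sets $P$, by (F1). Each has size at most $95n/96$, by (F9). Lemma 5 now gives, w.e.p., $|S\cap P|\le(\frac{95}{96}+\varepsilon)k$. This contradicts (8).

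### 7.2 The case $m>b_1$

An element of $A$ of odd order that fixes $x$ also fixes $sx$ for all $s\in S\cap P$, and is therefore trivial. So $H$ is a 2-group. Thus $\bar A$ is a primitive group of 2-power degree $|H|$ on the cosets of $\bar G$.

Put $F=F(\bar G)$. We claim that
$$|\bar M|\le m^2\qquad\text{and}\qquad|F|\le|\bar G:F|^4. \tag{9}$$

Suppose $\bar M$ is abelian. Then it is a 2-group. By Lemma 8, $M$ is semiregular, so $|\bar M|$ divides $m$. Since $\bar G$ acts faithfully and irreducibly on $\bar M$, the order of $F$ is odd. So $|\bar M|\le|\bar G:F|$, while $|F|\le|\bar M|^3$ by (F7). This gives (9).

Suppose $\bar M$ is nonabelian, and use the notation of (F8). Then $|\bar M|\le|R|^{2\ell}\le m^2$. We have $F\cap\bar M\le F(R)^\ell$ and $\bar A/\bar M\le C_2\wr\mathrm{Sym}(\ell)\le\mathrm{Sym}(2\ell)$. Using (F7),
$$|F|\le(4|F(R)|)^\ell\qquad\text{and}\qquad|\bar G:F|\ge|R:F(R)|^\ell .$$
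In both families of (F8), $4|F(R)|\le|R:F(R)|^4$. This proves (9). In particular $|\bar G:F|\ge m^{1/5}$.

Now consider the action of $A$ on $G/N$. Let $E$ be the set of points $\bar g$ whose $H$-orbit is exactly $\{\bar g,\bar g^{-1}\}$. Each such orbit is self-paired.

The number of self-paired suborbits is the sum of the Frobenius–Schur indicators of the constituents of the permutation character, counted with multiplicity. So it is at most the number of constituents. The restriction of this character to $\bar G$ is the regular character. By Cauchy–Schwarz and (F6),
$$|E|\le2\sum_{\psi\in\mathrm{Irr}(\bar G)}\psi(1)\le2m\,|\bar G:F|^{-1/4}\le2m^{19/20}.$$

Every element of $S\cap P$ not fixed by $H$ maps into $E$. By (8) and $(\ast)$, there are at least $k/3$ such elements. They have at least $j=\lceil k/6\rceil$ distinct colours. For fixed $N$ and $E$, this event has probability at most
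$$\frac{(2km^{-1/20})^j}{j!}\le(12e\,m^{-1/20})^j\le m^{-j/40},$$
provided $b_1$ is large.

The set $E$ is determined by the quotient datum. By (9) and Lemma 12, the total probability is at most
$$\sum_{m>b_1}m^{O(\log n)-j/40}\le e^{-ck}.$$
This completes the proof of Theorem 3. ∎

## 8. Proof of Theorem 1

Part (b) is Theorem 3 in Model U. Part (a) follows from Model D, because an automorphism of $\mathrm{Cay}(G,S)$ acts on both sides of $B(S)$.

For (c) and (d), work in Model D. We may assume that $B(S)$ is connected and that $\mathcal A(S)=G$. In both cases, the automorphisms preserving the sides then form exactly $G$. Any other automorphism $\sigma$ exchanges the sides and normalises $G$. After multiplying $\sigma$ by an element of $G$, there are $\alpha\in\mathrm{Aut}\,G$ and $y\in G$ with
$$g_0^{\,\sigma}=\alpha(g)_1,\qquad g_1^{\,\sigma}=(y\alpha(g))_0 .$$
There are at most $2^{2\log^2n}$ pairs $(\alpha,y)$.

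**(d)** The existence of $\sigma$ implies $y\alpha(S)\subseteq S'$. Given $S$ with $|S|\ge k/2$, this has probability at most $2^{2\log^2n}p^{k/2}$. That is at most $e^{-ck}$ in both ranges, since $p\le n^{-1/2}$ in the sparse range.

**(c)** If $G$ is abelian, then $g_0\leftrightarrow(g^{-1})_1$ is an automorphism, and the index is exactly 2.

Let $G$ be nonabelian. The existence of $\sigma$ implies that $S$ is invariant under the permutation $\tau(g)=(y\alpha(g))^{-1}$. By Lemma 4, w.e.p. any such $\tau$ fixes at least $(1-2\varepsilon)k$ elements of $S$.

Let $s$ be one of them, and define $\beta\in\mathrm{Aut}\,G$ by $\beta(u)=s^{-1}\alpha(u)s$. Then $\tau(su)=su$ if and only if $\beta(u)=u^{-1}$. Let $K$ be generated by the elements $u$ with $su\in S$ and $\beta(u)=u^{-1}$. Choose generators $u_1,\dots,u_j$ of $K$ among these elements, with $j\le\log n$.

The restriction of $\beta$ to $K$ is determined by the fact that it inverts each $u_i$. Therefore
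$$W=s\,\{u\in K:\beta(u)=u^{-1}\}$$
is determined by the set $I=\{s,su_1,\dots,su_j\}\subseteq S$ and the choice of $s\in I$. The set $W$ contains every $\tau$-fixed element of $S$, and $|W|\le3n/4$ by (F3). By Lemma 5, w.e.p. $|S\cap W|\le(\frac34+\varepsilon)k$ for all such $W$. This is a contradiction, so $\sigma$ does not exist. ∎

### The sharp exponent for uniformly random Cayley digraphs

For $p=1/2$ in part (a), a short direct argument identifies the best constant.

**Proposition 13.** *The proportion of subsets $S\subseteq G$ for which $\mathrm{Cay}(G,S)$ is not a DRR is at most $2^{-n/4+O(\log^6n)}$. For $G=C_2^d$ with $d\ge2$, it is at least $2^{-n/4}$.*

*Proof.* For $g\ne1$, the map $S\mapsto S\triangle Sg$ is $\mathbb F_2$-linear, with kernel of dimension at most $n/2$. So at most $n2^{0.6n}$ sets $S$ satisfy $|S\triangle Sg|\le n/100$ for some $g\ne1$.

For any other $S$, a random choice gives $O(\log n)$ vertices on which the out-neighbourhoods of any two distinct vertices differ. Hence $|\mathrm{Aut}\,\mathrm{Cay}(G,S)|\le2^{O(\log^2n)}$. By (F2), there are $2^{O(\log^6n)}$ possibilities for this group.

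If the group is larger than $G$, its vertex stabiliser fixes at most $n/2$ points, and so has at most $3n/4$ orbits. The set $S$ is a union of these orbits, which gives the upper bound.

For the lower bound, a transvection of $C_2^d$ preserves $2^{3n/4}$ subsets. ∎
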